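\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\median}{median}
\newcommand{\val}{\mathsf v}
\newcommand{\trop}{\mathfrak{trop}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\an}{\mathrm{an}}

\title{Family Floer SYZ singularities for K3 surfaces and higher conifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the family Floer version of the SYZ conjecture holds for a K\"ahler K3 surface if and only if the K\"ahler class is orthogonal to a nonzero isotropic integral class. The main step is to extend the family Floer mirror of a nodal special Lagrangian fibration over the $24$ singular values to a smooth proper analytic surface. We also generalize Yuan's theorem on the conifold to the fiber products $u_iv_i=h_i(z)$ in all dimensions and degrees, where the dual singular fibration is given by a single median.
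\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Strominger, Yau and Zaslow \cite{SYZ} proposed that mirror Calabi--Yau manifolds carry dual torus fibrations. Yuan made the duality precise. Family Floer theory produces a non-archimedean dual of the smooth part of a Lagrangian fibration \cite{Y1}, and his conjecture asks that this dual extend over the singular locus. He proved it for toric Calabi--Yau manifolds \cite{Y2}, the conifold \cite{Y3} and the $A_n$ smoothing \cite{Y4}. In these noncompact examples a torus symmetry and a superpotential determine the wall-crossing exactly.

This paper first extends the conifold theorem to a family of examples in every dimension. It then settles the conjecture for K3 surfaces, where neither tool is available.

\subsection{Main results}
Let $\Lambda=\C((T^{\R}))$ be the Novikov field, with valuation $\val$ and norm $|\cdot|=e^{-\val}$. Fix $n\ge2$ and polynomials $h_1,\dots,h_{n-1}\in\C[z]$ whose product has $d\ge1$ roots, all simple and nonzero. List the roots so that $|a_1|\le\dots\le|a_d|$, and let $\iota(k)$ be the index with $h_{\iota(k)}(a_k)=0$.

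On the A-side, take the smooth variety
\begin{equation}\label{eq:X}
X=\{(u,v,z)\in\C^{n-1}\times\C^{n-1}\times\C^*\mid u_iv_i=h_i(z)\text{ for all }i\}
\end{equation}
with the K\"ahler form $\omega=\frac{\sqrt{-1}}2\big(\sum_i (du_i\wedge d\bar u_i+dv_i\wedge d\bar v_i)+|z|^{-2}dz\wedge d\bar z\big)$.

On the B-side, take coordinates $y\in\mathbb G_m^{n-1}$, $\xi_0\in\mathbb A^1$, $\xi_1,\dots,\xi_{d-1}\in\mathbb P^1$ and $\xi_d^{-1}\in\mathbb A^1$ over $\Lambda$. Let $Y$ be defined, after clearing denominators, by
\begin{equation}\label{eq:Y}
\xi_{k-1}=(1+y_{\iota(k)})\,\xi_k\qquad(1\le k\le d).
\end{equation}
It is covered by the smooth affine charts $\xi_{k-1}\cdot\xi_k^{-1}=1+y_{\iota(k)}$, and it is a crepant resolution of $\{xx'=\prod_i(1+y_i)^{\deg h_i}\}$.

\begin{thm}\label{thm:local}
For all $n$ and all such $h_1,\dots,h_{n-1}$, the variety $Y$ is SYZ mirror to $X$.
\end{thm}

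The main theorem of \cite{Y3} is the case $n=3$, $h_i=z+c_i$ with $c_1>c_2>0$. The $A_{d-1}$ smoothing of \cite{Y4} is the case $n=2$. Here \emph{SYZ mirror} means that the following conjecture holds for $X$ with $\mathscr Y$ an analytic domain in $Y^{\an}$. We will have $\mathscr Y=Y^{\an}$.

\begin{conjecture}[{Yuan \cite{Y3}}]\label{conj}
Every Calabi--Yau manifold has a Lagrangian fibration $\pi$ with graded fibers over a topological manifold $B$, and there is a tropically continuous surjection $f:\mathscr Y\to B$ from a $\Lambda$-analytic space, such that:
\begin{enumerate}[(i)]
\item the singular loci of $\pi$ and $f$ are the same set $\Delta$;
\item the two integral affine structures on $B_0=B\setminus\Delta$ agree;
\item over $B_0$, the map $f$ is isomorphic to the family Floer dual $\pi_0^\vee:X_0^\vee\to B_0$.
\end{enumerate}
\end{conjecture}

The terms are recalled in \S\ref{ss:review}. Our principal result decides the conjecture for K3 surfaces.

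\begin{thm}\label{thm:K3}
Let $Z$ be a K3 surface with a K\"ahler form $\omega$. Conjecture~\ref{conj} holds for $(Z,\omega)$ if and only if there is a nonzero $e\in H^2(Z;\Z)$ with $e^2=0$ and $e\cdot[\omega]=0$.
\end{thm}

Thus the conjecture holds for every polarized K3 surface, since an indefinite lattice of rank $21$ has isotropic vectors. It fails for a very general K\"ahler class on any K3 surface. The necessity of the condition is immediate from a theorem of Entov and Verbitsky \cite{EV}. The new part is sufficiency, which rests on the next theorem.

Call $\pi:Z\to S^2$ a \emph{nodal fibration} of $(Z,\omega)$ if it is an elliptic fibration with $24$ fibers of type $I_1$ for a complex structure whose holomorphic symplectic form has real part $\omega$. After hyperk\"ahler rotation, these are the special Lagrangian fibrations with nodal singular fibers.

\begin{thm}\label{thm:extend}
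For every nodal fibration of a K3 surface, $\pi_0^\vee$ extends to a tropically continuous surjection $f:\mathscr Y\to S^2$ from a smooth proper $\Lambda$-analytic surface, and \textup{(i)--(iii)} hold. Near each singular value, $f$ is isomorphic to the Kontsevich--Soibelman model \eqref{eq:KS} on $\{xx'=1+y\}$.
\end{thm}

\subsection{Outline of the story}
In a K3 surface, disks of large energy return to every neighborhood of a singular fiber, and we do not compute their contributions. Instead we show that for each $E$, and a suitable almost complex structure, the disks of energy at most $E$ with boundary near the nodal fiber stay near it. So the mirror agrees with the local model up to an error $e^{-E/2}$, on a punctured neighborhood that shrinks as $E$ grows.

The shrinking is handled on the B-side. To an annulus around the singular value we attach a number that measures the failure of the functions of the model to lift to the mirror. This number is bounded by the same number for the inner boundary of the annulus. Letting the inner boundary shrink shows that it is zero. The lifts of $x$ and $x'$ then give an exact isomorphism on a neighborhood of fixed size.

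\subsection{Explicit mirror construction}
Put $\mu_i=\frac12(|u_i|^2-|v_i|^2)$. The fibration in Theorem~\ref{thm:local} is $\pi=(\mu,\log|z|):X\to\R^n$, with coordinates $(q,t)$ on the base. Its singular locus is
\[
\Delta=\Delta_1\cup\dots\cup\Delta_d,\qquad \Delta_k=\{q_{\iota(k)}=0,\ t=\log|a_k|\}.
\]
The components may cross or coincide. Define
\begin{gather*}
\psi(q,t)=t+\frac1{4\pi}\sum_i\int_{|z|\le e^t}\frac{|h_i'|^2\,dA}{\sqrt{q_i^2+|h_i|^2}},\\
\psi_k(q)=\psi(q,\log|a_k|),\qquad \ell_k(q)=\sum_{l\le k}\min\{0,q_{\iota(l)}\}.
\end{gather*}
The function $\psi$ is continuous and strictly increasing in $t$, and $j(q,t)=(q,\psi(q,t))$ is a homeomorphism of $\R^n$. On $Y^{\an}$ put $q_i=\val(y_i)$ and $s_k=\val(\xi_k)+\ell_k(q)\in[-\infty,\infty]$. The dual fibration is
\begin{equation}\label{eq:F}
f=j^{-1}\circ F,\qquad F=(q,s),\qquad s=\median\{s_0,\dots,s_d,\ \psi_1(q),\dots,\psi_d(q)\}.
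\end{equation}

The tori $\mathcal T_k=\{\xi_k\ne0,\infty\}$, with coordinates $(y,\xi_k)$, cover $Y$ except for the codimension-two sets $C_k=\{\xi_{k-1}=0,\ \xi_k=\infty\}$. On $C_k$ we have $y_{\iota(k)}=-1$ and $s=\psi_k$, so $f(C_k)=\Delta_k$. Hence the correspondence between missing points and singular fibers found in \cite{Y3} holds for all these varieties.

The paper is organized as follows.
\begin{itemize}
\item \S\ref{s:A} studies the Lagrangian tori and their disks, in $X$ and in a K3 surface.
\item \S\ref{s:Floer} states what we use from family Floer theory and computes the gluing for $X$.
\item \S\ref{s:B} studies $F$ and proves the rigidity of the two-dimensional model.
\item \S\ref{s:proof} proves the three theorems.
\end{itemize}

\subsection{Relation to earlier work}
The mirror \emph{spaces} for \eqref{eq:X} are known from disk counts of Chan--Pomerleano--Ueda \cite{CPU}, Lau \cite{Lau} and Kanazawa--Lau \cite{KL}, following Auroux \cite{Au}. Theorem~\ref{thm:local} supplies the dual \emph{fibration}. Its proof follows the method of \cite{Y3}, and \eqref{eq:F} condenses the medians and order statistics of \cite{Y3,Y4}. Yu and Yuan \cite{YY} have since applied that method to $Gr(2,4)$. In the other direction, Yuan \cite{Y5} found an exact K\"ahler form on $(\C^*)^2$ with no almost toric fibration.

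The K3 case is proposed as a problem in \cite{Y1,Y4}. Kontsevich and Soibelman \cite{KS} built an analytic K3 surface from affine data without Floer theory, and the local model is theirs. The existence of special Lagrangian fibrations from isotropic classes is known; see \cite{LLS}. The idea of constraining disks by the periods of a second symplectic form comes from Lin \cite{Lin1,Lin2}.

The closest result to Theorem~\ref{thm:extend} is due to Groman \cite{Gr}, building on \cite{GV}. From relative symplectic cohomology he constructs a normal Gorenstein surface over the whole base, with a volume form, for a class of singular fibers larger than ours. That surface is not defined through $\pi_0^\vee$. We know of no comparison between the two, so his theorem does not give (iii). He proves a Hartogs-type extension of functions for his mirror, and such an approach is also suggested in \cite{Y3}.

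We do not prove that the surface $\mathscr Y$ of Theorem~\ref{thm:extend} is algebraic or has trivial canonical bundle. We do not treat other Kodaira fibers, or compact manifolds of higher dimension.

\section{Lagrangian fibrations: A side}\label{s:A}

Energies are $E(\beta)=\frac1{2\pi}\int_\beta\omega$. Tori carry the spin structure of their invariant framing.

\subsection{Invariant tori and action coordinates}
The $i$-th circle of $T^{n-1}$ acts on $X$ with weights $(1,-1)$ on $(u_i,v_i)$, and $\mu$ is the moment map. Let $\gamma\subset\C^*$ be a smooth simple closed curve around the origin, bounding the disk $\mathbb D_\gamma$. Put
\[
L(q,\gamma)=\{\mu=q,\ z\in\gamma\}.
\]
This is a Lagrangian torus unless $\gamma$ contains a root $a_k$ with $q_{\iota(k)}=0$. The contraction of $\Omega=d\log z\wedge\bigwedge_i d\log u_i$ with the generators of the action is a constant multiple of $d\log z$. So these tori are graded, and the fibers of $\pi$ are special.

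We say that the torus lies on a \emph{wall} if $\gamma$ contains a root. It has \emph{type $k$} if it is off the walls and $\gamma$ encloses exactly $a_1,\dots,a_k$. In that case let $\sigma_1,\dots,\sigma_{n-1},\tau$ be the basis of $H_1$ dual to the angles $\arg u_i,\arg z$. Extend $\psi$ to all curves by
\[
\psi(q,\gamma)=\frac1{2\pi}\oint_\gamma\log|z|\,d\arg z+\frac1{4\pi}\sum_i\int_{\mathbb D_\gamma}\frac{|h_i'|^2\,dA}{\sqrt{q_i^2+|h_i|^2}}.
\]
It is continuous, and it increases strictly with $\mathbb D_\gamma$.

\begin{lem}\label{lem:action}
In a Lagrangian fibration by tori $L(q,\gamma)$, the action coordinates of $\sigma_i$ and $\tau$ at a fiber of type $k$ are $q_i$ and $\psi-\ell_k$. The same functions remain action coordinates across an adjacent wall.
\end{lem}

\begin{proof}
Take the primitive $\lambda=\frac12\sum(|u_i|^2d\arg u_i+|v_i|^2d\arg v_i)+\log|z|\,d\arg z$ of $\omega$. On the torus, $|v_i|^2=\sqrt{q_i^2+|h_i|^2}-q_i$ and $\arg v_i=\arg h_i-\arg u_i$. Hence
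\[
\lambda=\sum_i q_i\,d\arg u_i+\log|z|\,d\arg z+\sum_i\Big(\tfrac12\big(\sqrt{q_i^2+|h_i|^2}-|q_i|\big)-\min\{0,q_i\}\Big)d\arg h_i .
\]
Stokes' theorem and the argument principle give the periods of $\lambda/2\pi$.

Near a smooth fiber on a wall, $\psi-\ell_k$ is continuous. On each side it is the period of a class that winds once around $z=0$. The two periods differ by an integral combination of the $q_i$ that vanishes on the wall, where $q$ takes an open set of values. So they coincide.
\end{proof}

\subsection{Holomorphic disks in the fiber products}
Let $X^{(0)}$ be obtained from $X$ by adding the divisor $z=0$. For $i\ge1$, let $X^{(i)}$ be obtained by adding the divisor $u_i=\infty$. All of these are smooth, and $\Omega$ has a simple pole along the new divisor. So the Maslov index of a disk is twice its intersection number with that divisor \cite[Lemma 3.1]{Au}.

Given a compact subset of $X$, extend $\omega$ from a neighborhood of it to an invariant K\"ahler form on each $X^{(i)}$, by changing the term in $z$ or in $u_i$. Write $\mathbf y^\alpha$ for the monomial of $\alpha\in H_1(L)$. On a torus of type $k$, put
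\[
y_i=T^{q_i}\mathbf y^{\sigma_i},\qquad \xi=T^{\psi-\ell_k}\mathbf y^{\tau}.
\]

\begin{lem}\label{lem:disks}
A torus $L$ of type $k$ bounds no nonconstant stable disk of Maslov index $0$. Its disks of index $2$ are regular, and its superpotentials in $X^{(0)}$ and $X^{(i)}$ are
\[
W^{(0)}=\pm T^{c_0}\,\xi\prod_{l\le k}(1+y_{\iota(l)}),\qquad W^{(i)}=\pm T^{c_i}y_i^{-1}.
\]
The signs and the constants $c_i$ do not depend on $L$.
\end{lem}

\begin{proof}
If a stable disk misses $z=0$, then $z$ has degree zero on both sides of $\gamma$, and so is constant. Its value is not a root, so the disk lies in a product of smooth conics, where $L$ cuts out a product of circles. In $X$ it is therefore constant. In $X^{(i)}$, a disk of index $2$ is constant in the other factors and covers the disk around $u_i=\infty$ once. There is one such disk through each point of $L$. It is regular and has boundary $-\sigma_i$.

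In $X^{(0)}$ there are no spheres, and a disk of index $2$ is a section over $\mathbb D_\gamma$. Each $u_i$ is holomorphic with prescribed modulus on $\gamma$. Its zeros form an arbitrary subset of the enclosed roots of $h_i$, and they determine $u_i$ up to a phase. So each $I\subset\{1,\dots,k\}$ gives one disk through each point of $L$, with boundary $\tau+\sum_{l\in I}\sigma_{\iota(l)}$.

Along such a section the generators of the action are independent. The pair $(TX^{(0)},TL)$ is therefore an extension of $(T\mathbb D_\gamma,T\gamma)$ by a trivial pair, compatibly with the framing. Hence all these disks are regular and have the same sign. In each case the energy is the period of $\lambda/2\pi$ plus a constant, and Lemma~\ref{lem:action} gives the formulas.
\end{proof}

\subsection{Nodal fibrations on K3 surfaces}\label{ss:nodal}
Let $\pi$ be a nodal fibration of $(Z,\omega)$, with holomorphic symplectic form $\omega+\sqrt{-1}\eta_0$. Let $\zeta$ be a positive $(1,1)$-form. Given a real two-form $\eta$ close to $\eta_0$, apply Gram--Schmidt to $\zeta$ to get $\zeta'$ with $\zeta'\wedge\eta=0$ and $\zeta'^2=\eta^2$. Then $\eta\pm\sqrt{-1}\zeta'$ has type $(2,0)$ for an almost complex structure $J_\eta$. For the correct sign, $J_{\eta_0}$ is compatible with $\omega$. Thus
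\begin{equation}\label{eq:Jeta}
J_\eta\text{ is $\omega$-tame},\qquad \eta(v,J_\eta v)=0\quad\text{for all }v.
\end{equation}
For $\eta=\eta_0$ the fibers have constant phase. Since $Z$ is simply connected, they are graded for any choice of volume form.

\begin{prop}\label{prop:exist}
If a class $e$ as in Theorem~\ref{thm:K3} exists, then $(Z,\omega)$ has a nodal fibration.
\end{prop}

\begin{proof}
We use standard facts on K3 surfaces \cite{Huy}. Take $e$ primitive. By the theorems of Yau and Moser, $\omega$ belongs to a hyperk\"ahler triple $(\omega,\omega_2,\omega_3)$. Rotate the last two forms so that $e\cdot[\omega_2]=0$, and take the complex structure with holomorphic form $\omega+\sqrt{-1}\omega_2$.

By the local Torelli theorem, its small deformations that keep $e$ of type $(1,1)$ form a complex manifold $\mathcal D$ of dimension $19$. The periods $[\omega]+\sqrt{-1}\eta$ with $\eta\in\{[\omega],e\}^\perp$ and $\eta^2=[\omega]^2$ form a totally real submanifold $\mathcal R\subset\mathcal D$ of real dimension $19$. By Moser's theorem, it suffices to find a point of $\mathcal R$ whose surface has an elliptic fibration with $24$ fibers of type $I_1$.

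The classes $\eta$ span $\{[\omega],e\}^\perp$. So a very general point of $\mathcal R$ has N\'eron--Severi group $\Z e$, and its surface has an elliptic fibration with fiber class $\pm e$. Near this point the fibration deforms over $\mathcal D$, because $h^1=h^2=0$ for the line bundle of a fiber.

The locus where the discriminant has a multiple root is analytic. It is a proper subset of $\mathcal D$: the corresponding Jacobian fibrations have at most $17$ moduli, and the elliptic K3 surfaces with a given Jacobian have one. A proper analytic subset contains no open piece of $\mathcal R$. This gives the required point.
\end{proof}

Let $M$ be the surface \eqref{eq:X} with $n=2$ and $h_1=z-1$. It deformation retracts onto its singular fiber, an immersed sphere with one transverse double point.

\begin{lem}\label{lem:model}
Let $S=\pi^{-1}(b_0)$ be a singular fiber of a nodal fibration. For a small disk $U\ni b_0$, there is a symplectic embedding $\pi^{-1}(U)\to M$ that takes $S$ to the singular fiber and every other fiber to a torus $L(q,\gamma)$. The map $\theta(b)=(q,\psi(q,\gamma))$ is an open embedding of $U$ in $\R^2$.
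\end{lem}

\begin{proof}
Both nodes are focus-focus points. Near $S$ there is a Hamiltonian circle action that preserves the fibers and is free away from the node \cite{Zung}. Eliasson's normal form \cite{VW} identifies neighborhoods of the two nodes, symplectically and equivariantly, and it matches the branches of the singular fibers.

The circle rotates each of the two spheres about the preimages of the node. So this identification extends to an equivariant diffeomorphism of the spheres. The equivariant Weinstein neighborhood theorem, relative to the neighborhoods of the nodes, extends it to an equivariant symplectic embedding.

A nearby fiber is an invariant Lagrangian, so it lies in a level $\mu=q$. Its quotient by the circle is an embedded curve $\gamma\subset\C^*$. This curve encloses the origin, because the first homology of the fiber surjects onto $H_1(S)$. Distinct fibers with the same $q$ give disjoint, hence nested, curves. So $\theta$ is injective. It is continuous, and therefore open by invariance of domain.
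\end{proof}

We use this embedding to regard $S$ and its neighborhood as lying in both $Z$ and $M$.

\subsection{Holomorphic disks near a nodal fiber}
Say that a tame $J$ is \emph{confining} if the following holds. For every $E>0$ and every neighborhood $N$ of $S$, there is a neighborhood $V$ of $S$ such that, for all tame $J'$ close enough to $J$, every $J'$-holomorphic stable disk of energy at most $E$ with boundary in $V$ lies in $N$.

\begin{prop}\label{prop:confine}
\begin{enumerate}[(1)]
\item There is a confining $J$ on $Z$.
\item Every tame $J$ on $M$ is confining.
\item Each smooth fiber in $Z$ bounds no nonconstant stable disk for some tame $J$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: small primitives.} Let $\alpha$ be a closed two-form that pulls back to zero on the sphere. We construct a primitive $\kappa$ near $S$, smooth off the node, with $|\kappa|\le C\dist(\cdot,S)$.

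Start with a smooth primitive $\kappa_0$ on a neighborhood that retracts onto $S$. Its pull-back to the sphere is exact. Adding a closed form, we can make the potential agree at the two preimages of the node. Subtracting an exact form, we can then make the pull-back zero.

Choose coordinates $(a,b)\in\R^2\times\R^2$ at the node in which the branches are $b=0$ and $a=0$. Along them $\kappa_0$ equals $\langle A(a),db\rangle$ and $\langle B(b),da\rangle$, with $A(0)=B(0)=0$. Let $\phi$ be homogeneous of degree zero, smooth off the origin, equal to $1$ near the first branch and to $0$ near the second. Put
\[
g=\phi\,\langle A(a),b\rangle+(1-\phi)\langle B(b),a\rangle .
\]
Then $g=0$ and $dg=\kappa_0$ along $S$, and $g$ has bounded second derivatives. Such functions also exist near the smooth points of $S$, and a partition of unity patches them. The form $\kappa=\kappa_0-dg$ is Lipschitz and vanishes along $S$, as required.

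\emph{Step 2: cutting off.} For any $\varepsilon>0$ there is a smooth $\chi$ with values in $[0,1]$ that is $0$ near $S$, is $1$ outside an arbitrarily small neighborhood of $S$, and satisfies $|d\chi|\le\varepsilon/\dist(\cdot,S)$. To get one, smooth a slowly varying function of $\log\dist(\cdot,S)$. The form
\begin{equation}\label{eq:cut}
\alpha_\chi=\alpha-d\big((1-\chi)\kappa\big)=\chi\alpha+d\chi\wedge\kappa,\qquad |d\chi\wedge\kappa|\le C\varepsilon,
\end{equation}
is smooth and closed, and it vanishes near $S$. Its class $[\alpha]$ in cohomology relative to $S$ does not depend on $\chi$.

\emph{Step 3: the choice of $J$ on $Z$.} Closed forms that vanish near $S$ represent all of $H^2(Z,S;\R)$. Add a small one to $\eta_0$ so that the resulting class $[\eta]$ is nonzero on every non-torsion element of $H_2(Z,S;\Z)$. This only requires avoiding countably many hyperplanes. Take $J=J_\eta$.

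Let $u$ be $J'$-holomorphic of energy at most $E$, with boundary close to $S$. Its area is at most $CE$. So its periods against a fixed basis of closed forms vanishing near $S$ are bounded. Modulo torsion, $[u]\in H_2(Z,S;\Z)$ therefore lies in a finite set that depends only on $E$.

If the boundary lies in a small neighborhood of $S$ on which $\chi=0$, then \eqref{eq:Jeta} and \eqref{eq:cut} give
\[
|\langle[\eta],[u]\rangle|=\Big|\int u^*\eta_\chi\Big|\le C\big(\|J'-J\|_{C^0}+\varepsilon\big)E .
\]
For $\varepsilon$ small and $J'$ close to $J$, this forces $[u]$ to be torsion. In $M$ the same conclusion holds for every $J$, because $H_2(M,S)=0$.

\emph{Step 4: confinement.} We may assume that $N$ is relatively compact. By the monotonicity lemma, a disk that leaves $N$ has symplectic area at least $\hbar>0$ in a small ball centered on $\partial N$. Here $\hbar$ is uniform in $J'$ and independent of $\varepsilon$, and we may take $\chi=1$ on all these balls. Since $[u]$ is torsion,
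\[
0=\int u^*\omega_\chi\ge\hbar-C\varepsilon E .
\]
This is impossible for small $\varepsilon$, which proves (1) and (2).

For (3), choose $\eta$ as in Step 3 with the smooth fiber $L$ in place of $S$. A $J_\eta$-holomorphic stable disk with boundary on $L$ has $\int u^*\eta=0$. So its class is torsion and its energy is zero.
\end{proof}

\section{Family Floer T-duality construction}\label{s:Floer}

\subsection{A review of the construction}\label{ss:review}
Analytic spaces are in the sense of Berkovich. Let $\trop:(\mathbb G_m^n)^{\an}\to\R^n$ be the coordinatewise valuation. A point in the base of a proper map is \emph{smooth} if, near it, the map is isomorphic to $\trop$ over an open set. An \emph{affinoid torus fibration} is a map all of whose base points are smooth. It induces an integral affine structure on its base \cite[\S4]{KS}. A map is \emph{tropically continuous} if it is locally a continuous function of the valuations of finitely many nonzero rational functions \cite{Y3}.

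Let $\pi_0$ be a semipositive smooth Lagrangian torus fibration on an open subset of a symplectic manifold that is closed or convex at infinity. The construction of \cite{Y1} starts from a tame $J$ and a fine, locally finite cover of the base by convex rational polyhedra $P_i$ with base points $b_i$. We use the following properties, and no other Floer theory.

\begin{enumerate}[(F1)]
\item Each chart has an obstruction ideal. Its vanishing is independent of the choices, and it vanishes if $L_{b_i}$ bounds no nonconstant stable disk of Maslov index $0$. If all these ideals vanish, the charts $\trop^{-1}(P_i)$ glue to an affinoid torus fibration $\pi_0^\vee:X_0^\vee\to B_0$. Up to isomorphism over $B_0$, it is independent of $J$ and of all other choices. It induces the affine structure of $\pi_0$.

\item The transition maps have the form
\[
\mathbf y^\alpha\longmapsto T^{\langle\alpha,b_j-b_i\rangle}\,\mathbf y^\alpha\exp\Big\langle\alpha,\sum_{\beta}T^{E(\beta)}\mathbf y^{\partial\beta}\,\mathfrak C_{0,\beta}\Big\rangle ,
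\]
where $\beta$ runs over classes of Maslov index $0$ and positive energy. The coefficient $\mathfrak C_{0,\beta}\in H^1(L_{b_j})$ is computed from stable disks of index $0$ and energy at most $E(\beta)$, along a path of almost complex structures. These differ from $J$ only near the fibers, and they are arbitrarily close to $J$ when the polyhedra are small. By the reverse isoperimetric inequality, we may take the polyhedra so small that each $T^{E(\beta)}\mathbf y^{\partial\beta}$ that occurs has valuation at least $E(\beta)/2$.

\item The local superpotentials glue to a function on $X_0^\vee$. Suppose $L_{b_i}$ bounds no nonconstant stable disk of index $0$ and its disks of index $2$ are regular. Then the local superpotential is their signed count through a point, with weights $T^{E(\beta)}\mathbf y^{\partial\beta}$.

\item Suppose that two ambient manifolds share an open set, with the same $\omega$ and $J$ on it. Suppose this set contains the fibers and, in both manifolds, all the stable disks in (F2) of energy at most $E$. Then the choices can be made so that the terms with $E(\beta)\le E$ in the two transition maps agree.
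\end{enumerate}

Property (F4) is read off from the construction. The moduli spaces up to energy $E$ are the same in the two manifolds, and perturbations are chosen by induction on the energy, so the same ones can be used in both. The case $E=\infty$ is how partial compactifications enter in \cite{Y2,Y3}.

\subsection{Explicit gluing}
Define open subsets $V_0,\dots,V_d$ of $\R^n$ as follows. A point $(q,s)$ lies in $V_k$ if, for every $l$ with $q_{\iota(l)}=0$,
\[
s>\psi_l(q)\ \text{ when }l\le k,\qquad s<\psi_l(q)\ \text{ when }l>k .
\]
We consider two fibrations at once. The first is the smooth part of $\pi:X\to\R^n$, and for it we put $\theta=j$. The second is the fibration in $M$ over $U\setminus\{b_0\}$ from Lemma~\ref{lem:model}.

\begin{prop}\label{prop:glue}
In both cases there is a morphism $g:X_0^\vee\to Y^{\an}$ with the following property. Each point of the base has a neighborhood $P$ and an index $k$ with $\theta(P)\subset V_k$ such that $g$ identifies $(\pi_0^\vee)^{-1}(P)$ with $\{p\in\mathcal T_k^{\an}\mid(q,s_k)\in\theta(P)\}$, and $(q,s_k)\circ g=\theta\circ\pi_0^\vee$ there.
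\end{prop}

\begin{proof}
The walls are nowhere dense, so we take all base points off them. Then the obstruction ideals vanish. Let $P$ be a polyhedron whose base point has type $k$.

We first arrange that $\theta(P)\subset V_k$. In the first case it suffices to take $P$ inside a coordinate box disjoint from $\Delta$. In the second, the wall and the line $q=0$ are disjoint closed subsets of the punctured disk, so we may assume that $P$ misses one of them. When $q=0$, the curve $\gamma$ is disjoint from the unit circle, so it encloses the root exactly when $\psi>\psi_1(0)$. This gives the inclusion.

Send the chart over $P$ to $\mathcal T_k$ by $(y,\xi_k)=(y,\xi)$. By Lemma~\ref{lem:action}, this map has the stated image and valuations. It remains to compare two charts.

Stable disks of index $0$ in any $X^{(i)}$ miss the added divisor, by positivity of intersections. By the maximum principle they stay in a fixed compact subset of $X$. So (F4) lets us compute a given transition map in each of the $X^{(i)}$. By (F3) and Lemma~\ref{lem:disks}, it preserves $y_1,\dots,y_{n-1}$ and
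\[
\xi_0=\xi_k\prod_{l\le k}(1+y_{\iota(l)}).
\]
The product is not a zero divisor, so these functions determine the transition map. By \eqref{eq:Y}, it is the transition map between the corresponding tori in $Y$.
\end{proof}

\section{Tropically continuous fibrations: B side}\label{s:B}

\subsection{The median map}

\begin{prop}\label{prop:F}
The map $F:Y^{\an}\to\R^n$ of \eqref{eq:F} is a proper, tropically continuous surjection with singular locus $j(\Delta)$. Moreover,
\[
F^{-1}(V_k)=\{p\in\mathcal T_k^{\an}\mid(q,s_k)\in V_k\},\qquad\text{and } s=s_k\text{ on this set}.
\]
\end{prop}

\begin{proof}
We have $\val(1+y_i)\ge\min\{0,q_i\}$, with equality if $q_i\ne0$. So $s_{l-1}\ge s_l$, with equality if $q_{\iota(l)}\ne0$. Also $\psi_1\le\dots\le\psi_d$.

Since $s_0>-\infty$ and $s_d<\infty$, the median is finite, and $F$ is tropically continuous by its formula. The inequalities $s_d\le s\le s_0$ bound $|\xi_0|$ and $|\xi_d^{-1}|$ over compact sets. So $F$ is proper.

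Let $(q,c)\in V_k$ and suppose $s_k>c$. Then $s_0,\dots,s_k$ all exceed $c$. Fix $l>k$. If $q_{\iota(l')}\ne0$ for all $k<l'\le l$, then $s_l=s_k>c$. Otherwise $\psi_l\ge\psi_{l'}>c$ for one such $l'$. So at least $d+1$ of the $2d+1$ entries exceed $c$, and $s>c$. Symmetrically, $s_k<c$ implies $s<c$.

If $(q,s)\in V_k$, take $c=s$. If $(q,s_k)\in V_k$, take $c$ slightly above and slightly below $s_k$. In both cases we get $s=s_k$. This proves the displayed statement. Thus, over $V_k$, the map $F$ is $\trop$ in the affine chart $(q,s-\ell_k(q))$.

A point outside $j(\Delta)$ lies in $V_k$ for $k=\#\{l\mid\psi_l(q)<s\}$, so it is smooth. The image of $F$ is closed and dense, so $F$ is onto.

Near a general point of $j(\Delta_l)$, the charts on the two sides differ by a positive multiple of $\min\{0,q_{\iota(l)}\}$ plus a linear function. The affine structure therefore has nontrivial monodromy around this point, which cannot be smooth. The singular locus is closed, so it equals $j(\Delta)$.
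\end{proof}

\subsection{Approximate isomorphisms}
For the rest of this section, $n=2$ and $d=1$. When $q\ne0$ we have $s=s_0=s_1$, so $F$ depends only on the value $\psi_1(0)$. After rescaling the coordinates and translating the base, we get the model of \cite[\S8]{KS}:
\begin{equation}\label{eq:KS}
\begin{gathered}
Y=\{xx'=1+y,\ y\ne0\},\qquad F=(q,s),\\
q=\val(y),\qquad s=\median\{\val(x),\ \min\{0,q\}-\val(x'),\ 0\}.
\end{gathered}
\end{equation}
All norms below are supremum norms. Over a convex rational polygon in an affine chart, the monomials are orthogonal. Polygons are allowed to be segments or points.

\begin{defn}
Let $G:\mathcal X\to U$ be an affinoid torus fibration over an open set $U\subset\R^2\setminus\{0\}$, and let $0<\epsilon<1$. A \emph{trivialization} over $Q\subset U$ is an isomorphism $\phi:G^{-1}(Q)\to F^{-1}(Q)$ over $Q$. Two trivializations are \emph{$\epsilon$-close} if $|\phi^*w/\phi'^*w-1|\le\epsilon$ on their common domain for both coordinates $w$ of each torus chart. We call $G$ \emph{$\epsilon$-standard} over $U$ if $U$ has an open cover with pairwise $\epsilon$-close trivializations.
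\end{defn}

Expanding in monomials, closeness means that $\|\phi^*w-\phi'^*w\|\le\epsilon\|w\|$ for all functions $w$ over all small polygons. So it is independent of the chart, and it is transitive. The next lemma is a form of Cartan's lemma in which $\epsilon$ does not deteriorate.

\begin{lem}\label{lem:cartan}
Suppose $G$ is $\epsilon$-standard over $U$, and $Q\subset U$ is a convex rational polygon in a torus chart. Then there is a trivialization over $Q$ that is $\epsilon$-close to all the given ones.
\end{lem}

\begin{proof}
Cut $Q$ by a fine grid and use induction. It suffices to treat $Q=Q'\cup Q''$, cut along a line, with trivializations $\phi',\phi''$ over the two halves. By convexity, the norm of each monomial over one of the halves is attained over $Q'\cap Q''$. So a function $w$ over $Q'\cap Q''$ is a sum of functions over $Q'$ and over $Q''$, each of norm at most $\|w\|$.

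The automorphism $\vartheta=\phi'\phi''^{-1}$ multiplies the coordinates by $1+w_1$ and $1+w_2$, with $\|w_a\|\le\epsilon$. Splitting the $w_a$ gives automorphisms $\vartheta',\vartheta''$ over the halves, $\epsilon$-close to the identity, such that $\vartheta'^{-1}\vartheta\,\vartheta''^{-1}$ is $\epsilon^2$-close to the identity. Iterating and passing to the limit, we may arrange that $\vartheta=\vartheta'\vartheta''$. Then $\vartheta'^{-1}\phi'$ and $\vartheta''\phi''$ glue.
\end{proof}

\subsection{Rigidity of the focus-focus model}

\begin{thm}\label{thm:rigid}
Let $G$ be an affinoid torus fibration over a punctured neighborhood of $0\in\R^2$. Suppose that for every $\epsilon\in(0,1)$ it is $\epsilon$-standard over some smaller punctured neighborhood. Then $G$ is isomorphic to $F$ over a punctured neighborhood of $0$.
\end{thm}

The neighborhoods and the trivializations for different $\epsilon$ need not be related. To prepare the proof, put $P_R=\{|q|\le R,\ -R\le s\le R+\min\{0,q\}\}$. Then
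\[
F^{-1}(P_R)=\{|q|\le R,\ |x|\le e^R,\ |x'|\le e^R\}
\]
is affinoid. Let $A_R$ be its algebra. For $0<r\le R$, the set $K(r,R)=P_R\setminus\operatorname{int}P_r$ is the union of four convex polygons in $P_R$, whose preimages are given by
\[
Q_+:\ q\ge r,\qquad Q_-:\ q\le-r,\qquad Q_1:\ |x|\ge e^r,\qquad Q_2:\ |x'|\ge e^r .
\]
We use the coordinates $(y,x)$ over $Q_1$ and $(y,x')$ over $Q_2$. Either pair works over $Q_\pm$. Put $Q_{\pm a}=Q_\pm\cap Q_a$.

Let $C^0$ be the sum of the algebras of functions over the four polygons, and $C^1$ the sum over the four sets $Q_{\pm a}$. Both carry the maximum norm. Define $\delta_0:C^0\to C^1$ by $(\delta_0c)_{\pm a}=c_\pm-c_a$. Since $Q_+\cap Q_-=\emptyset$ and $Q_1\cap Q_2\subset Q_-$, its kernel consists of the functions over $K(r,R)$. For $r\le r'\le R'\le R$, the complex for $(r,R)$ restricts term by term to the complex for $(r',R')$.

\begin{lem}\label{lem:linear}
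Restriction identifies $A_R$ isometrically with $\ker\delta_0$. There is a linear map $H:C^1\to C^0$ of norm at most $1$, commuting with restrictions, such that $\rho=1-\delta_0H$ satisfies
\[
\rho\,\delta_0=0,\qquad \|\rho b\|=\|(\rho b)|_{(r,r)}\|\quad\text{for all }b\in C^1.
\]
\end{lem}

\begin{proof}
Give $x,x',y$ the weights $1,-1,0$. All the spaces are completed orthogonal sums of their weight spaces. By the symmetry between $x$ and $x'$, it suffices to treat one weight $k\ge0$.

Over $P_R$, $Q_1$, $Q_\pm$ and $Q_{\pm1}$, a function of weight $k$ is $x^kw(y)$, and its norm is $e^{kR}\|w\|$. Over $Q_2$ and $Q_{\pm2}$ it is $x'^{-k}w(y)$, and its norm is $e^{-kr}\|w\|$. In each case $\|w\|$ is taken over the relevant interval of $q$. So in this weight, restriction from $P_R$ to $Q_1$ and restriction from $Q_\pm$ to $Q_{\pm1}$ are bijective isometries.

Given $b$, define $c=Hb$ as follows. Put $c_1=0$, and let $c_\pm$ be the extension of $b_{\pm1}$. Write $b_{\pm2}-c_\pm=x'^{-k}\sum_m\alpha_m^\pm y^m$, and put
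\[
c_2=-x'^{-k}\Big(\sum_{m<0}\alpha_m^+y^m+\sum_{m\ge0}\alpha_m^-y^m\Big).
\]
For $m<0$ the maximum of $|y^m|$ on $|q|\le R$ is attained at $q=R$, and for $m\ge0$ it is attained at $q=-R$. Hence $\|c\|\le\|b\|$. These formulas commute with restrictions.

The only nonzero components of $\rho b$ are
\[
(\rho b)_{+2}=x'^{-k}\sum_{m\ge0}(\alpha_m^+-\alpha_m^-)y^m,\qquad
(\rho b)_{-2}=x'^{-k}\sum_{m<0}(\alpha_m^--\alpha_m^+)y^m .
\]
Their norms are attained at $|x'|=e^r$ with $q=r$ and $q=-r$ respectively. These points lie over $K(r,r)$, which proves the identity for $\|\rho b\|$.

Finally, the formulas show that $H\delta_0c=c$ whenever $c_1=0$. Every cochain of weight $k$ is the sum of such a cochain and an element of $A_R$. So $\ker\delta_0=A_R$ and $\rho\delta_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Take $\epsilon=\frac12$. Choose $R$ with $\epsilon e^{3R}<1$ such that $G$ is $\epsilon$-standard over an open set containing $P_R\setminus\{0\}$.

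\emph{Step 1: the obstruction.} Form the analogous complex for $G$ over $K(r,R)$. Lemma~\ref{lem:cartan} gives pairwise $\epsilon$-close trivializations over the four polygons. They identify the terms of this complex isometrically with $C^0$ and $C^1$. Its differential becomes $\delta=\delta_0+\nu$ with $\|\nu\|\le\epsilon$.

As in the homological perturbation lemma, put $\tilde a=(1+H\nu)^{-1}a$ for $a\in A_R$. Then $\|\tilde a-a\|\le\epsilon\|a\|$. From $\tilde a=a-H\nu\tilde a$ we get
\begin{equation}\label{eq:obs}
\delta\tilde a=\rho\,\nu\tilde a,\qquad\text{and hence}\qquad\rho\,\delta\tilde a=\delta\tilde a .
\end{equation}
For any $c\in C^0$, the element $a=c-H\delta_0c$ lies in $A_R$, and $(1+H\nu)c=a+H\delta c$. Therefore
\begin{equation}\label{eq:dec}
c=\tilde a+c'',\qquad \|a\|\le\|c\|,\qquad\|c''\|\le\|\delta c\| .
\end{equation}
Let $o(r,R)$ be the operator norm of $a\mapsto\delta\tilde a$. By \eqref{eq:obs}, $o(r,R)\le\epsilon$. The same definitions apply to any pair of radii, and to any four trivializations that are pairwise close with a constant less than $1$.

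\emph{Step 2: the number $o$ is independent of the trivializations.} Let $o$ and $o'$ come from two choices. Let $c=\tilde a$ for the first choice. Applying \eqref{eq:dec} for the second, write $c=c'+c''$ with $\|\delta c'\|\le o'\|a\|$ and $\|c''\|\le\|\delta c\|$.

Now compute with the first choice. By \eqref{eq:obs} and $\rho\delta_0=0$,
\[
\delta c=\rho\,\delta c=\rho\,\delta c'+\rho\,\nu c''.
\]
So $\|\delta c\|\le\max\{o'\|a\|,\ \|\nu\|\,\|\delta c\|\}$. Since $\|\nu\|<1$, this gives $o\le o'$. Symmetry gives equality.

\emph{Step 3: the obstruction vanishes.} Let $r\le r_0\le R$. Restrict the trivializations over $K(r,R)$ to $K(r_0,R)$ and to $K(r,r)$. The map $a\mapsto\tilde a$ commutes with these restrictions, and $\delta\tilde a$ lies in the image of $\rho$. So Lemma~\ref{lem:linear} gives
\[
o(r_0,R)\le o(r,R)\le o(r,r).
\]
Given $\epsilon'\in(0,1)$, take $r$ so small that $G$ is $\epsilon'$-standard near $K(r,r)$. By Step 2 we may compute $o(r,r)$ with $\epsilon'$-close trivializations, and so $o(r,r)\le\epsilon'$. Hence $o(r_0,R)=0$ for all $r_0$.

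\emph{Step 4: the isomorphism.} By Step 3 and \eqref{eq:dec}, the map $a\mapsto\tilde a$ is a bijective isometry from $A_R$ to the functions on $G^{-1}(K(r,R))$. This holds for every $r$ and is compatible with restriction. So each function over $K(R,R)$ extends uniquely to $P_R\setminus\{0\}$, with the same norm.

Let $\hat x,\hat x'$ be the extensions of the lifts of $x,x'$ defined over $K(R,R)$, and put $\hat y=\hat x\hat x'-1$. Fix $r$, and let $\phi$ denote any of the four trivializations over $K(r,R)$. They are $\epsilon$-close to those chosen for $K(R,R)$, because both sets are close to the given local ones.

Thus $\hat x$ differs from the lift $\tilde x$ defined over $K(r,R)$ by at most $\epsilon e^R$ over $K(R,R)$, and hence over all of $K(r,R)$. The same holds for $x'$. Consequently
\[
\|\hat x-\phi^*x\|\le\epsilon e^R,\qquad \|\hat x'-\phi^*x'\|\le\epsilon e^R,\qquad\|\hat y-\phi^*y\|\le\epsilon e^{2R}.
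\]
Over each polygon, both torus coordinates have absolute value at least $e^{-R}$. So over each polygon, the morphism $(\hat x,\hat x',\hat y)$ to $Y^{\an}$ is $\phi$ followed by an automorphism that is $\epsilon e^{3R}$-close to the identity. It is therefore an isomorphism over every $K(r,R)$, and hence over $P_R\setminus\{0\}$.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\subsection{Proof of Theorem~\ref{thm:local}}
Propositions~\ref{prop:glue} and~\ref{prop:F} show that $F\circ g=j\circ\pi_0^\vee$, and that $g$ is an isomorphism locally over the base. So $g$ identifies $\pi_0^\vee$ with the restriction of $f=j^{-1}\circ F$ over $B_0$. This is (iii), and (ii) follows from (F1). By Proposition~\ref{prop:F}, the map $f$ is a tropically continuous surjection with singular locus $\Delta$, which is (i). \qed

\subsection{Proof of Theorem~\ref{thm:extend}}
The fibers are graded, so all Maslov indices vanish and the fibration is semipositive. The obstruction ideals vanish by Proposition~\ref{prop:confine}(3) and (F1). Thus $\pi_0^\vee$ is an affinoid torus fibration over the complement of the $24$ singular values.

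Fix a singular value $b_0$ and the embedding of Lemma~\ref{lem:model}. Use $\theta$, translated so that $\theta(b_0)=0$, as a coordinate on the base. The tori over $U\setminus\{b_0\}$ have a family Floer dual in $Z$ and another in $M$. By Propositions~\ref{prop:glue} and~\ref{prop:F}, the dual in $M$ is isomorphic to the model \eqref{eq:KS}.

Choose a confining $J$ on $Z$. Choose a tame structure on $M$ that is standard at infinity and equals $J$ on a neighborhood $N$ of $S$. It is also confining. Given $\epsilon\in(0,1)$, put $E=-2\log\epsilon$. By confinement there is a disk $U'\ni b_0$ with the following property. In both manifolds, and for all nearby almost complex structures, every stable disk of energy at most $E$ with boundary over $U'$ lies in $N$.

By (F1), we may construct both duals over $U'\setminus\{b_0\}$ with these almost complex structures and with the same fine cover. By (F4), their transition maps have the same terms of energy at most $E$. By (F2), the remaining terms have norm at most $e^{-E/2}=\epsilon$. The identity maps of the charts therefore show that $\pi_0^\vee$ is $\epsilon$-standard over $U'\setminus\{b_0\}$.

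Theorem~\ref{thm:rigid} now identifies $\pi_0^\vee$ with $F$ over $P_R\setminus\{0\}$ for some $R$. Glue $F^{-1}(\operatorname{int}P_R)$ to $X_0^\vee$ along this identification, and do the same at the other singular values. We obtain $f:\mathscr Y\to S^2$.

Locally over $S^2$, the map $f$ is either $\trop$ or $F$. So $\mathscr Y$ is smooth, separated and without boundary, and $f$ is a proper, tropically continuous surjection. Hence $\mathscr Y$ is compact, and so it is proper over $\Lambda$. By Proposition~\ref{prop:F}, the singular locus of $f$ is exactly the set of $24$ points. Conditions (ii) and (iii) hold by construction and (F1). \qed

\medskip
The result does not depend on the isomorphism supplied by Theorem~\ref{thm:rigid}. Indeed, by Lemma~\ref{lem:linear}, $f^{-1}(P_R)$ is the spectrum of the algebra of functions on $(\pi_0^\vee)^{-1}(P_R\setminus\{0\})$.

\subsection{Proof of Theorem~\ref{thm:K3}}
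Suppose the class $e$ exists. Proposition~\ref{prop:exist} gives a nodal fibration, and its fibers are graded by \S\ref{ss:nodal}. Theorem~\ref{thm:extend} then gives the conjecture.

Conversely, suppose the conjecture holds. A smooth fiber $L$ is a Lagrangian torus of Maslov class zero. Entov and Verbitsky \cite[Theorem 1.1]{EV} proved that, for any K\"ahler-type symplectic form on a K3 surface, such a torus has a nonzero and primitive homology class. Let $e$ be the Poincar\'e dual of $[L]$. Then $e^2=-\chi(L)=0$ and $e\cdot[\omega]=\int_L\omega=0$. \qed

\end{document}
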